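\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lm}[dfn]{Lemma}
\newtheorem{crl}[dfn]{Corollary}
\newtheorem{prop}[dfn]{Proposition}
\renewcommand{\refname}{Bibliography}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\oH}{\overline{\mathbb{H}}{}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\Iso}{{\rm Iso}}
\newcommand{\Ext}{{\rm Ext}}

\begin{document}
\title{Convex surfaces with cusps\\ in hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a compact hyperbolizable 3-manifold whose boundary components have genus greater than one. We prove that every metric on $\partial M$ of curvature at least $-1$ in the sense of Alexandrov, with finitely many cusps or none, is the boundary metric of a unique convex subset of a convex cocompact manifold. No regularity is assumed. In particular, this proves Prosanov's conjecture on ideal quasifuchsian polyhedra. Uniqueness follows from a rigidity theorem for unbounded convex sets in $\H^3$, which also shows that a quasicircle is determined by the gluing map of its convex hull.
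\end{abstract}

\section{Introduction}

\subsection{Theorems of Alexandrov, Pogorelov and Rivin}

The boundary of a compact convex set in $\H^3$ inherits a path metric of curvature at least $-1$ in the sense of Alexandrov. Alexandrov~\cite{Ale} showed that every such metric on the sphere arises in this way, provided that doubly covered planar sets are allowed. Pogorelov~\cite{Pog} showed that the metric determines the set. Rivin~\cite{Riv} obtained both statements for ideal polyhedra and \emph{cusp metrics}, that is, complete hyperbolic metrics of finite area on the punctured sphere.

Let $S_g$ be a closed orientable surface of genus $g>1$. A Fuchsian manifold is a complete hyperbolic 3-manifold that retracts onto a totally geodesic copy of $S_g$. The convex hull of finitely many ideal points on one side of this surface is called an ideal Fuchsian polyhedron. The next result is due to Schlenker~\cite{Sch1} and Fillastre~\cite{Fil}, and Prosanov~\cite{Pro1} gave it a variational proof.

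\begin{thm}\label{fuchs}
Each cusp metric on $S_g$ with $n>0$ punctures is induced on the upper boundary of exactly one ideal Fuchsian polyhedron, up to isometry.
\end{thm}

Doubling the polyhedron along its totally geodesic boundary gives a convex set with two isometric boundary components. Our aim is to remove this symmetry, the restriction on the topology, and the assumption of constant curvature.

\subsection{Ideal quasifuchsian polyhedra and convex realizations}

Let $F$ be a quasifuchsian manifold and $\overline F\cong S_g\times[-1,1]$ be its union with the boundary at infinity. Choose a nonempty finite set in each component of $\partial\overline F$. The closed convex hull of these points is an \emph{ideal quasifuchsian polyhedron}. Its boundary in $F$ consists of two surfaces with cusp metrics. They may touch the convex core and may be bent along laminations with infinitely many leaves. We prove Conjecture~1.7 of~\cite{Pro1}:

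\begin{thm}\label{qf}
Let $V_+,V_-\subset S_g$ be nonempty finite sets and $d_\pm$ be cusp metrics on $S_g\setminus V_\pm$. Then there exist a quasifuchsian manifold $F$, an ideal quasifuchsian polyhedron in $F$, and isometries $j_\pm$ from $(S_g\setminus V_\pm,d_\pm)$ onto its two boundary components that extend to homotopic maps $S_g\to\overline F$. These data are unique up to isometry.
\end{thm}

The homotopy condition is our way of expressing the compatibility of markings required in~\cite{Pro1}. The Fuchsian situation is the case $d_+=d_-$.

Theorem~\ref{qf} is a special case of a more general result, which is convenient to state in the universal cover. We use the Klein model, in which $\oH^3$ is the closed unit ball of $\R^3$ with boundary $\S^2$. A \emph{convex body} is a compact convex set $P\subset\oH^3$ of dimension 2 or 3. In dimension 2, by $\partial P$ we mean the double of $P$ along its relative boundary. Thus $\partial P$ is always a topological sphere. It splits into the \emph{ideal part} $\Lambda(P)=P\cap\S^2$ and the \emph{finite part} $\Sigma(P)=\partial P\setminus\Lambda(P)$. The latter carries the intrinsic path metric. Here and below, distinct components are at infinite distance.

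Throughout the paper $M$ is a compact connected orientable 3-manifold with nonempty boundary. We assume that all boundary components have genus greater than one and that the interior admits a convex cocompact hyperbolic metric. Fix one such metric and write $M=(\H^3\cup\Omega)/G$, where $\Omega\subset\S^2$ is the domain of discontinuity of the Kleinian group $G\cong\pi_1(M)$. Let $V\subset\partial M$ be a finite set, possibly empty, and $\tilde V\subset\Omega$ be its preimage. A length metric $d$ on $\partial M\setminus V$ lifts to a length metric $\tilde d$ on $\Omega\setminus\tilde V$.

\begin{dfn}
A \emph{convex realization} of $d$ is a triple $(\rho,P,j)$, where
\begin{itemize}
\item $\rho:G\to\Iso^+(\H^3)$ is a faithful convex cocompact representation, with limit set $\Lambda_\rho$;
\item $P$ is a $\rho(G)$-invariant convex body;
\item $j:\Omega\to\partial P\setminus\Lambda_\rho$ is an equivariant homeomorphism that maps $(\Omega\setminus\tilde V,\tilde d)$ isometrically onto $\Sigma(P)$.
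\end{itemize}
Two realizations are \emph{equivalent} if an isometry $A$ of $\H^3$ satisfies $A(P)=P'$ and $A\circ j=j'$. In this case $A$ conjugates $\rho$ to $\rho'$.
\end{dfn}

In other words, $d$ is the boundary metric of a convex subset of $\H^3/\rho(G)$ having one ideal vertex for each point of $V$. We call $d$ \emph{admissible} if it is complete, has curvature at least $-1$ in the sense of Alexandrov, and is isometric to a hyperbolic cusp near each point of $V$. Our main result is

\begin{thm}\label{main}
Every admissible metric on $\partial M\setminus V$ has a convex realization, and any two of its convex realizations are equivalent.
\end{thm}

The uniqueness part holds for an arbitrary length metric $d$, whatever its behavior near $V$. For $V=\emptyset$ we obtain Pogorelov's theorem for manifolds:

\begin{crl}\label{compact}
Suppose that two hyperbolic metrics on $M$ with convex boundary, of arbitrary regularity, induce the same path metric on $\partial M$. Then they are related by an isometry that fixes $\partial M$ pointwise and is homotopic to the identity.
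\end{crl}

\subsection{Rigidity of convex bodies}

Our uniqueness argument needs no group action.

\begin{thm}\label{rigid}
Let $P$ and $P'$ be convex bodies and $f:\partial P\to\partial P'$ be a homeomorphism that maps $\Sigma(P)$ isometrically onto $\Sigma(P')$. Assume that the graph
$$\{(\xi,f(\xi)):\xi\in\Lambda(P)\}\subset\S^2\times\S^2$$
has zero two-dimensional Hausdorff measure. Then $f$ is induced by an isometry of $\H^3$.
\end{thm}

Some hypothesis at infinity is necessary, as one sees by comparing a half-space with a wedge. Ours holds whenever both ideal parts have zero area and $f$ is quasisymmetric on $\Lambda(P)$, see Lemma~\ref{qs}.

Bonsante, Danciger, Maloni and Schlenker~\cite{BDMS} proved that every quasisymmetric homeomorphism of the circle is the gluing map between the two sides of the convex hull of some quasicircle. They left open whether the quasicircle is unique. The next corollary shows that it is. Recall that a compact set $C\subset\S^2$ is \emph{removable} if every homeomorphism of $\S^2$ that is conformal outside $C$ is a M\"obius map. Quasicircles are removable.

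\begin{crl}\label{jordan}
Let $P$ and $P'$ be the convex hulls of Jordan curves $C$ and $C'$ in $\S^2$, where $C$ is removable. Then every homeomorphism $\partial P\to\partial P'$ that maps $\Sigma(P)$ isometrically onto $\Sigma(P')$ is induced by an isometry of $\H^3$.
\end{crl}

\subsection{Related work and perspectives}

Several cases of Theorem~\ref{main} with $V=\emptyset$ are known. For smooth metrics of curvature greater than $-1$, existence is due to Labourie~\cite{Lab} and uniqueness to Schlenker~\cite{Sch2}. Slutskiy~\cite{Slu} proved existence for general metrics when $M=S_g\times[-1,1]$. Prosanov~\cite{Pro3} proved existence for cone-metrics, together with uniqueness for a generic class of them. In~\cite{Pro2} he proved the rigidity of Fuchsian manifolds with general convex boundary.

The closest result is very recent. Dular and Schlenker~\cite{DS} proved Thurston's conjecture that the boundary metric of the convex core determines a convex cocompact manifold. This is the case where $V=\emptyset$ and $d$ is hyperbolic. They use an integral formula and estimates for the dual volume. They also obtain infinitesimal rigidity, which we do not address. Our proof is independent of theirs.

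Luo, Luo and Rao~\cite{LLR} extended Pogorelov's theorem to convex bodies whose ideal parts have zero length, and Zhao~\cite{Zha} allowed round discs in the ideal part. These results do not assume that the isometry extends to infinity, so Theorem~\ref{rigid} does not formally contain them. On the other hand, they do not apply to quasifuchsian limit sets. They rely on Pogorelov's theorem, while our argument reproves it in $\H^3$.

The strategy of producing three fixed points where an index count permits only two is borrowed from the work of He and Schramm~\cite{HS} on circle packings. We apply it to the composition of the boundary isometry with the nearest point projection. For existence we use smooth approximation, as in~\cite{Slu}, and compare the boundary metric with the conformal structure at infinity, in the spirit of Sullivan's theorem~\cite{EM}.

We do not prove existence for metrics whose ends are not hyperbolic cusps. Our proof is also not constructive, and a variational proof of Theorem~\ref{qf} along the lines of~\cite{Pro1} remains desirable.

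\subsection{Overview of the paper}

Section~\ref{HG} collects the background. In Section~\ref{RG} we prove Theorem~\ref{rigid}. In Section~\ref{UN} we deduce the uniqueness part of Theorem~\ref{main} and both corollaries. Section~\ref{EX} contains the existence part and the proof of Theorem~\ref{qf}.

\section{Hyperbolic geometry}\label{HG}

\subsection{The nearest point projection}

By $\dist$ we denote the distance in $\H^3$ and by $|\cdot|$ the Euclidean norm in $\R^3$. If $P$ has dimension 2, a point of $\partial P$ is replaced by its image in $P$ whenever we regard it as a point of $\oH^3$.

Let $P$ be a convex body. A \emph{normal ray} at $x\in\Sigma(P)$ is a geodesic ray from $x$ that is orthogonal to a supporting plane and points away from $P$. In dimension 2 it must leave from the side to which $x$ belongs. There is at least one normal ray at every $x$. Each $y\in\oH^3\setminus P$ lies on exactly one normal ray or is its ideal endpoint, and we denote the origin of this ray by $\pi(y)$. With $\pi(y)=y$ for $y\in P$, this defines a continuous retraction $\pi:\oH^3\to P$, see~\cite{EM}. We extend it to $\R^3$ by $\pi(y)=\pi(y/|y|)$ for $|y|>1$. On $\R^3\setminus P$ we view $\pi$ as a continuous map to $\partial P$.

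The map $\pi:\S^2\to\partial P$ has degree $\pm1$. Indeed, in dimension 3 it is homotopic to the inclusion in the complement of an interior point of $P$. In dimension 2 it is one-to-one over the interior of each side. We orient $\partial P$ so that the degree is $+1$. Then $\pi$ has degree one on the boundary of every Euclidean $\e$-neighborhood of $P$.

The following estimate is standard.

\begin{lm}\label{contr}
Let $y,y'\in\H^3$ be at distances $s,s'\ge0$ from $P$, and let $l=\dist(\pi(y),\pi(y'))$. Then
\begin{equation}\label{cosh}
\cosh\dist(y,y')-1\ \ge\ \cosh s\,\cosh s'\,(\cosh l-1).
\end{equation}
In particular, if a curve of length $L$ stays at distance at least $s$ from $P$, then its projection has length at most $L/\cosh s$.
\end{lm}

\begin{proof}
In the hyperboloid model write $y=x\cosh s+n\sinh s$, where $x=\pi(y)$ and $n$ is the unit vector of the normal ray. If $s=0$, take $n=0$. Define $x'$ and $n'$ similarly. By convexity, $\langle n,x'\rangle\le0$ and $\langle n',x\rangle\le0$. Hence $\langle n-n',x\rangle\ge0\ge\langle n-n',x'\rangle$, so $n-n'$ is not time-like. This gives $\langle n,n'\rangle\le1$. Therefore
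\begin{align*}
-\langle y,y'\rangle&\ge\cosh s\cosh s'\cosh l-\sinh s\sinh s'\\
&=\cosh s\cosh s'(\cosh l-1)+\cosh(s-s'),
\end{align*}
and (\ref{cosh}) follows. For the last claim apply (\ref{cosh}) to fine partitions of the curve.
\end{proof}

We also need Alexandrov's theorem on the convergence of intrinsic metrics.

\begin{thm}\label{conv}
Let 3-dimensional convex bodies $P_k$ converge to a convex body $P$ in the Hausdorff metric, and let $\pi_k$ and $\pi$ be the projections. Suppose that $\xi_k,\eta_k\in\S^2$ converge to $\xi,\eta\in\S^2\setminus P$. Then the distance between $\pi_k(\xi_k)$ and $\pi_k(\eta_k)$ in $\Sigma(P_k)$ converges, in $[0,\infty]$, to the distance between $\pi(\xi)$ and $\pi(\eta)$ in $\Sigma(P)$.
\end{thm}

See~\cite[Chapters III and XII]{Ale}, and also~\cite[Section 2]{AKP} and~\cite[Section 5.1]{LW}. The points $\xi$ and $\eta$ serve only to specify the sides when $P$ has dimension 2. The unbounded case reduces to the compact one by intersecting all bodies with a large ball, since paths of bounded length from a bounded set do not reach its boundary.

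\subsection{Convex cocompact groups}

A homeomorphism $\beta$ between subsets of $\S^2$ that is quasisymmetric satisfies, for some constant $H$,
\begin{equation}\label{weak}
|x-y|\le|x-z|\quad\Longrightarrow\quad|\beta(x)-\beta(y)|\le H|\beta(x)-\beta(z)|.
\end{equation}
This is the only property of quasisymmetric maps that we use. Quasiconformal homeomorphisms of $\S^2$ are quasisymmetric.

Let $\Lambda_G$ be the limit set of $G$, let $\rho$ be a faithful convex cocompact representation of $G$, and let $o\in\H^3$. The following facts are classical, see~\cite{Mar,MT,Tuk}.

\begin{itemize}
\item[(a)] The set $\Lambda_\rho$ is perfect and has zero area. It lies in every nonempty closed $\rho(G)$-invariant subset of $\oH^3$.
\item[(b)] There is an equivariant quasisymmetric homeomorphism $\beta_\rho:\Lambda_G\to\Lambda_\rho$ such that $\gamma_ko\to\xi\in\Lambda_G$ implies $\rho(\gamma_k)o\to\beta_\rho(\xi)$. Its inverse is also quasisymmetric.
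\item[(c)] If $X\subset\oH^3\setminus\Lambda_\rho$ is compact, then the Euclidean diameter of $\rho(\gamma)X$ tends to zero as $\gamma$ leaves finite subsets of $G$.
\item[(d)] (Marden's isomorphism theorem.) An equivariant $K$-quasiconformal homeomorphism $\Omega\to\S^2\setminus\Lambda_\rho$ extends to a $K$-quasiconformal homeomorphism of $\S^2$. Also, every quasiconformal conjugate of $G$ in $\Iso^+(\H^3)$ is convex cocompact.
\end{itemize}

\begin{lm}\label{ext}
Let $P$ be a $\rho(G)$-invariant convex body and $j:\Omega\to\partial P\setminus\Lambda_\rho$ be a continuous injective equivariant map. Then $j$ and $\beta_\rho$ together form a homeomorphism $\S^2\to\partial P$.
\end{lm}

\begin{proof}
Let $x_k\in\Omega$ converge to $\xi\in\Lambda_G$. Write $x_k=\gamma_ky_k$ with $y_k$ in a fixed compact set $Y\subset\Omega$. By (c) applied to $G$ and $Y\cup\{o\}$, we have $\gamma_ko\to\xi$. By (b), and by (c) applied to $\rho$ and $j(Y)\cup\{o\}$, we get $j(x_k)\to\beta_\rho(\xi)$. So the combined map is continuous. It is injective, and a continuous injection between 2-spheres is a homeomorphism.
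\end{proof}

\section{Rigidity of convex bodies}\label{RG}

In this section $P$, $P'$ and $f$ are as in Theorem~\ref{rigid}, and $\pi$, $\pi'$ are the projections to $P$, $P'$. After composing $f$ with a reflection, we may assume that it preserves orientation. For $A\in\Iso^+(\H^3)$ define
$$T_A=A\circ f\circ\pi:\R^3\setminus P\to\oH^3,\qquad T'_A=A^{-1}\circ f^{-1}\circ\pi':\R^3\setminus P'\to\oH^3.$$
Thus $T_A$ has a fixed point exactly when, for some $x\in\Sigma(P)$, the point $Af(x)$ lies on a normal ray at $x$ and is not its origin.

\begin{dfn}
By $\nu(A)$ we denote the number of fixed points of $T_A$ plus the number of fixed points of $T'_A$.
\end{dfn}

The theorem follows from two lemmas, proved in Subsections~\ref{sectwo} and~\ref{secthree}.

\begin{lm}\label{two}
For every $A\in\Iso^+(\H^3)$ we have $\nu(A)\le2$.
\end{lm}

\begin{lm}\label{three}
If $\dist(x,y)\ne\dist(f(x),f(y))$ for some $x,y\in\Sigma(P)$, then $\nu(A)\ge3$ for some $A\in\Iso^+(\H^3)$.
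\end{lm}

\begin{proof}[Proof of Theorem~\ref{rigid}]
By these lemmas, $f$ preserves $\dist$ on $\Sigma(P)$. Hence there is an isometry $A$ of $\H^3$ with $f(x)=A(x)$ in $\oH^3$ for all $x\in\Sigma(P)$. The set $\Lambda(P)$ is a projection of the graph, so it has zero area, and $\Sigma(P)$ is dense in $\partial P$. Thus the equality holds on all of $\partial P$, and $A(P)=P'$. In dimension 2, the map $A^{-1}\circ f$ either is the identity of the double or exchanges its sides. In the latter case we compose $A$ with the reflection in the plane of $P$.
\end{proof}

Both lemmas rest on the following observation. It is the only step in their proofs that uses the assumption that $f$ is an intrinsic isometry.

\begin{prop}\label{stable}
Let $y$ be a fixed point of $T_A$. Then $y\in\H^3$, and $y$ is an isolated zero of index $+1$ of the vector field $z-T_A(z)$. If $U$ is a neighborhood of $y$, then $T_B$ has a fixed point in $U$ for all $B$ sufficiently close to $A$. The same holds for $T'_A$.
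\end{prop}

\begin{proof}
We have $y\in\oH^3\setminus P$. Hence $\pi(y)\in\Sigma(P)$ and $y=Af(\pi(y))\in\H^3$. We may assume that $U$ is a closed hyperbolic ball centered at $y$, at distance $s>0$ from $P$. By Lemma~\ref{contr}, a segment of length $L$ in $U$ projects to a path in $\Sigma(P)$ of length at most $L/\cosh s$. The map $Af$ preserves the length of this path. So $T_A$ is $(1/\cosh s)$-Lipschitz on $U$. It has no other fixed point in $U$, and it maps $U$ into the interior of $U$.

The ball $U$ is convex in $\R^3$. Therefore $z-T_A(z)$ is linearly homotopic to $z-y$ without zeros on $\partial U$, and the index is $+1$. For $B$ close to $A$ the map $T_B$ still sends $U$ into itself, so it has a fixed point there.
\end{proof}

\subsection{The proof of Lemma~\ref{two}}\label{sectwo}

Call $A$ \emph{generic} if the points $x$ and $Af(x)$ of $\oH^3$ are distinct for every $x\in\partial P$.

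\begin{prop}\label{generic}
Generic elements are dense in $\Iso^+(\H^3)$.
\end{prop}

\begin{proof}
Let $X$ be $\H^3$ or $\S^2$, let $m=\dim X$, and let $Z\subset X\times X$ have zero $m$-dimensional Hausdorff measure. The group acts transitively on $X$, so the map
$$\Iso^+(\H^3)\times X\to X\times X,\qquad(A,x')\mapsto(Ax',x')$$
is a submersion. Its fibers have dimension $6-m$. Hence the preimage of $Z$ has zero 6-dimensional Hausdorff measure, and so does its projection to the 6-dimensional group $\Iso^+(\H^3)$.

We apply this to the graph of $f$ over $\Lambda(P)$, with $m=2$, and to the graph of $f$ over $\Sigma(P)$, with $m=3$. The first is a null set by hypothesis. The second is a Lipschitz image of the surface $\Sigma(P)$, which has $\sigma$-finite area, so it is a null set too. Every non-generic $A$ belongs to one of the two resulting projections.
\end{proof}

By Proposition~\ref{stable}, the set where $\nu\ge3$ is open. So it suffices to prove that $\nu(A)=2$ for generic $A$. Replacing $P'$ by $A(P')$ and $f$ by $Af$, we may assume that $A$ is the identity. Write $T$ and $T'$ for the two maps. Let $k$ be the degree of
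$$\partial P\to\R^3\setminus\{0\},\qquad x\mapsto x-f(x).$$

Let $P_\e$ be the closed Euclidean $\e$-neighborhood of $P$. Since $\pi$ is continuous and fixes $P$, we can choose $\e<1$ such that
$$|y-\pi(y)|<\min_{x\in\partial P}|x-f(x)|\qquad\text{for all }y\in P_\e.$$
Then $T$ has no fixed points in $P_\e\setminus P$. On $\partial P_\e$ the field $y-T(y)$ is linearly homotopic without zeros to $\pi(y)-f(\pi(y))$, so it has degree $k$. On the sphere $|y|=3$ it has degree $1$, because $|T(y)|\le1$. Hence the indices of its zeros between these two spheres add up to $1-k$. By Proposition~\ref{stable}, the map $T$ has exactly $1-k$ fixed points.

In the same way, $T'$ has exactly $1-k'$ fixed points, where $k'$ is the degree of $x'\mapsto x'-f^{-1}(x')$ on $\partial P'$. Since $f$ preserves orientation, $k'$ is the degree of $x\mapsto f(x)-x$ on $\partial P$. The antipodal map of the 2-sphere has degree $-1$, so $k'=-k$. Altogether
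$$\nu(A)=(1-k)+(1+k)=2.$$
This finishes the proof of Lemma~\ref{two}.

\subsection{The proof of Lemma~\ref{three}}\label{secthree}

Perturbing the given points and adding a third one, we find $x_1,x_2,x_3\in\Sigma(P)$ with the following properties. They are distinct as points of $\H^3$, so are their images $f(x_i)$, and $f$ changes at least one of the three distances.

Choose a normal ray $c_i$ of $P$ at $x_i$ and a normal ray $c'_i$ of $P'$ at $f(x_i)$, both parametrized by length. For $t\in\R$ put $t^+=\max(t,0)$, $t^-=\max(-t,0)$ and
$$p_i(t)=c_i(t^+),\qquad q_i(t)=c'_i(t^-).$$
Suppose that $Aq_i(t)=p_i(t)$. If $t>0$, then $c_i(t)$ is a fixed point of $T_A$. If $t<0$, then $c'_i(-t)$ is a fixed point of $T'_A$. In both cases we say that the fixed point lies \emph{over} $x_i$. If $t=0$, then $Af(x_i)=x_i$.

\begin{prop}\label{solve}
There exist $(t_1,t_2,t_3)\ne0$ and $A\in\Iso^+(\H^3)$ such that $Aq_i(t_i)=p_i(t_i)$ for $i=1,2,3$.
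\end{prop}

\begin{proof}
For $i\ne h$, inequality (\ref{cosh}) and the triangle inequality show that $\dist(c_i(s),c_h(s'))-s-s'$ is bounded on $[0,\infty)^2$. The same holds for $c'_i$ and $c'_h$. Therefore
$$\Phi_{ih}({\bf t}):=\dist(p_i(t_i),p_h(t_h))-\dist(q_i(t_i),q_h(t_h))=t_i+t_h+O(1)$$
uniformly in ${\bf t}\in\R^3$. So the continuous map $\Phi=(\Phi_{12},\Phi_{23},\Phi_{31})$ is at bounded distance from the invertible linear map $L({\bf t})=(t_1+t_2,t_2+t_3,t_3+t_1)$. The map ${\bf t}\mapsto{\bf t}-L^{-1}\Phi({\bf t})$ is bounded, and by Brouwer's theorem it has a fixed point $\bf t$. Then $\Phi({\bf t})=0$, and ${\bf t}\ne0$ by the choice of the points $x_i$. Two triples in $\H^3$ with the same pairwise distances are related by an orientation-preserving isometry.
\end{proof}

After renumbering, $t_1\ne0$. There are three cases.

If $t_2\ne0$ and $t_3\ne0$, then there is a fixed point over each $x_i$, and $\nu(A)\ge3$.

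Suppose that exactly one of them vanishes, say $t_3$. For small $s>0$ choose $B$ close to $A$ with $Bf(x_3)=c_3(s)$. This gives a fixed point over $x_3$. The fixed points over $x_1$ and $x_2$ persist by Proposition~\ref{stable}, and they now lie over points close to $x_1$ and $x_2$. Hence $\nu(B)\ge3$.

Finally, suppose that $t_2=t_3=0$. Then $\dist(x_2,x_3)=\dist(f(x_2),f(x_3))=:l>0$. The continuous functions
$$s\mapsto\dist(c_2(s),x_3),\qquad s'\mapsto\dist(f(x_2),c'_3(s'))$$
equal $l$ at zero. By (\ref{cosh}) they exceed $l$ at positive arguments. So they take a common value at some arbitrarily small $s,s'>0$. The pairs $(Af(x_2),Ac'_3(s'))$ and $(c_2(s),x_3)$ are then congruent, and both are close to $(x_2,x_3)$. Hence there is $B$ close to $A$ with
$$Bf(x_2)=c_2(s),\qquad Bc'_3(s')=x_3.$$
This gives fixed points over $x_2$ and $x_3$, while the one over $x_1$ persists nearby. Again $\nu(B)\ge3$, and Lemma~\ref{three} is proved.

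\section{Uniqueness of convex realizations}\label{UN}

It remains to check the hypothesis of Theorem~\ref{rigid} in the situations of interest.

\begin{lm}\label{qs}
Let $X,X'\subset\S^2$ be compact sets of zero area and $\beta:X\to X'$ be a quasisymmetric homeomorphism. Then the graph of $\beta$ has zero two-dimensional Hausdorff measure.
\end{lm}

\begin{proof}
For $r>0$ let $\{x_i\}$ be a maximal subset of $X$ with pairwise distances at least $r$. The sets $X_i=\{x\in X:|x-x_i|<r\}$ cover $X$. Put
$$r_i=\sup_{x\in X_i}|\beta(x)-\beta(x_i)|.$$
By (\ref{weak}), we have $r_i\le H|\beta(x_i)-\beta(x_h)|$ for all $h\ne i$. So the open discs in $\S^2$ with centers $\beta(x_i)$ and radii $r_i/2H$ are disjoint. The open discs with centers $x_i$ and radius $r/2$ are disjoint too.

As $r\to0$, we have $\max_i r_i\to0$. Hence the two families lie in arbitrarily small neighborhoods of $X'$ and $X$. The areas of these neighborhoods tend to zero, so $\sum_i(r^2+r_i^2)\to0$. The part of the graph over $X_i$ has diameter at most $2(r+r_i)$, and the claim follows.
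\end{proof}

\begin{proof}[Proof of uniqueness in Theorem~\ref{main}]
Let $(\rho,P,j)$ and $(\rho',P',j')$ be convex realizations of the same length metric. By Lemma~\ref{ext}, the map $j'\circ j^{-1}$ extends to a homeomorphism $f:\partial P\to\partial P'$, which equals $\beta_{\rho'}\circ\beta_\rho^{-1}$ on $\Lambda_\rho$. It maps $\Sigma(P)$ isometrically onto $\Sigma(P')$. We have $\Lambda(P)=\Lambda_\rho\cup j(\tilde V)$. The graph of $f$ over $\Lambda_\rho$ is a null set by (a), (b) and Lemma~\ref{qs}, and $j(\tilde V)$ is countable. By Theorem~\ref{rigid}, $f$ is induced by an isometry of $\H^3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{compact}]
The developing map of each metric embeds the universal cover $\tilde M$ in $\H^3$ as a closed convex set, and the holonomy is convex cocompact. So we get two convex realizations of one metric, with $V=\emptyset$. An equivalence between them yields an equivariant isometry between the two metrics on $\tilde M$ that is the identity on $\partial\tilde M$. It descends to $M$, and the geodesic homotopy connects it to the identity.
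\end{proof}

\begin{proof}[Proof of Corollary~\ref{jordan}]
Denote the homeomorphism by $f$. We may assume that it preserves orientation. By Sullivan's theorem~\cite{EM}, there is a homeomorphism $\sigma:\S^2\to\partial P$ that is the identity on $C$ and maps each component of $\S^2\setminus C$ quasiconformally onto a component of $\Sigma(P)$. Let $\sigma'$ be such a map for $C'$. Then $w=\sigma'^{-1}\circ f\circ\sigma$ is a homeomorphism of $\S^2$ that is quasiconformal outside $C$.

By the measurable Riemann mapping theorem, there is a quasiconformal homeomorphism $w'$ of $\S^2$ such that $w'\circ w$ is conformal outside $C$. Since $C$ is removable, $w'\circ w$ is a M\"obius map, so $w$ is quasiconformal on $\S^2$. Removable sets have zero area, hence so do $C$ and $C'=w(C)$. As $f=w$ on $C$, Lemma~\ref{qs} and Theorem~\ref{rigid} apply.
\end{proof}

\section{Existence of convex realizations}\label{EX}

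Let $d$ be an admissible metric. We approximate it by smooth metrics, show that the representations realizing them do not degenerate, and identify the limit.

\subsection{Smooth approximation}

\begin{lm}\label{smooth}
There are smooth Riemannian metrics $d_k$ on $\partial M$ of curvature greater than $-1$ such that $d_k\to d$ and $\tilde d_k\to\tilde d$ as distance functions, uniformly on compact subsets of each component of $\partial M\setminus V$ and of $\Omega\setminus\tilde V$ respectively.
\end{lm}

\begin{proof}
Write the cusp at $v\in V$ as $dr^2+e^{-2r}d\theta^2$. For large $R$ replace the part $r\ge R$ by
$$dr^2+\left(e^{-R}\,\frac{\sinh(R+1-r)}{\sinh1}\right)^2d\theta^2,\qquad R\le r\le R+1,$$
where $r=R+1$ corresponds to $v$. The new piece is a disc in a hyperbolic cone of angle less than $2\pi$, and the derivative of the warping function jumps down at $r=R$. So we obtain a metric of curvature at least $-1$ on the closed surface $\partial M$. For a given compact subset of a component of $\partial M\setminus V$ or $\Omega\setminus\tilde V$, the distances do not change once $R$ is large.

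A compact Alexandrov surface of curvature at least $-1$ is a Gromov--Hausdorff limit of smooth surfaces of curvature at least $-1$, see~\cite[Theorem A.1]{Ric}. By Perelman's stability theorem~\cite{Kap}, these surfaces can be identified with the limit so that the distance functions converge uniformly. We may take the identifications smooth, since homeomorphisms of surfaces are uniform limits of diffeomorphisms. Multiplying the metrics by constants slightly greater than one makes the curvature bound strict. Uniform convergence of length metrics on a closed surface lifts to locally uniform convergence on a cover. A diagonal sequence has the required properties.
\end{proof}

By Labourie's theorem~\cite{Lab} (see also~\cite{Sch2}), every smooth metric on $\partial M$ of curvature greater than $-1$ is induced by a hyperbolic metric on $M$ with smooth strictly convex boundary. So $d_k$ has a convex realization $(\rho_k,P_k,j_k)$ with $\Lambda(P_k)=\Lambda_{\rho_k}$ and $\Sigma(P_k)$ smooth. Let $u_k(x)$ be the ideal endpoint of the normal ray at $j_k(x)$. Then
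$$u_k:\Omega\to\S^2\setminus\Lambda_{\rho_k}$$
is an equivariant diffeomorphism, and we may assume that it preserves orientation. The pullback of the conformal structure of $\S^2$ descends to a conformal structure $c_k$ on $\partial M$.

\subsection{The conformal structures at infinity}

\begin{lm}\label{bounded}
The sequence $c_k$ is bounded in the Teichm\"uller space of $\partial M$.
\end{lm}

\begin{proof}
Let $h_k$ be the Riemannian metric whose value at $x\in\Omega$ is the pullback by $u_k$ of the visual metric on $\S^2$ seen from $j_k(x)$. It descends to $\partial M$ and belongs to the class $c_k$. In the hyperboloid model it is induced by the map $j_k+n_k$ into the light cone, where $n_k$ is the outer unit normal. Hence $h_k={\rm I}+2\,{\rm II}+{\rm III}$ in terms of the fundamental forms of $\Sigma(P_k)$. By convexity, $h_k$-lengths are at least $d_k$-lengths.

Visual metrics seen from two points at distance at most $1$ differ by a factor of at most $e$, and $u_k$ is injective. Lifting a ball to $\Omega$, we see that every $d_k$-ball of radius $1$ in $\partial M$ has $h_k$-area at most $4\pi e^2$.

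Fix a component $S$ of $\partial M$. Let $c_0$ be the conformal structure on $S$ coming from $\Omega/G$ and $g_0$ be its hyperbolic metric. Take $\e>0$ smaller than the injectivity radius of $g_0$. For $v\in V\cap S$ choose disjoint closed discs $D_v$ around $v$ and smaller open discs $D'_v$ whose closures lie in the interiors of $D_v$. Put $X=S\setminus\bigcup D'_v$. This compact set is covered by finitely many $d$-balls of radius $1/2$. For large $k$ it is covered by the same number of $d_k$-balls of radius $1$. Thus the $h_k$-area of $X$ is bounded independently of $k$.

Let $q:S\to S$ be a continuous map that is homotopic to the identity and constant on each $D_v$. Choose $\delta>0$ with two properties. First, $2\delta<d(\partial D_v,\partial D'_v)$ for all $v$. Second, $q$ maps subsets of $X$ of $d$-diameter at most $2\delta$ to sets of $g_0$-diameter less than $\e$. Let $k$ be so large that $|d_k-d|<\delta$ on $X\times X$.

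Define the \emph{weight} of an arc to be the $d_k$-length of its part in $X$. An arc of weight at most $\delta$ either lies in $X$, or meets some $D'_v$ and is then unable to leave $D_v$. In both cases its image under $q$ has $g_0$-diameter less than $\e$.

Now let $\gamma$ be an essential closed curve of weight $L$. Then $L>\delta$, since otherwise $q(\gamma)$ would be contractible. Cut $\gamma$ into $\lceil L/\delta\rceil\le2L/\delta$ arcs of weight at most $\delta$, and replace their images under $q$ by $g_0$-segments. This shows that the $g_0$-length $\ell_0(\gamma)$ of the geodesic homotopic to $\gamma$ is at most $2\e L/\delta$.

We use the conformal metric that equals $h_k$ on $X$ and vanishes elsewhere as a test metric for extremal length. The bounds on area and length give
$$\Ext_{c_k}(\gamma)\ge a\,\ell_0(\gamma)^2\ge a'\,\Ext_{c_0}(\gamma)$$
for all essential simple closed curves $\gamma$, with $a,a'>0$ independent of $k$ and $\gamma$. The second inequality holds because $\ell_0^2/\Ext_{c_0}$ extends to a positive continuous function on the compact space of projective measured laminations. By Kerckhoff's formula~\cite{Ker}, the Teichm\"uller distance from $c_0$ to $c_k$ equals $\frac12\log\sup_\gamma\left(\Ext_{c_0}(\gamma)/\Ext_{c_k}(\gamma)\right)$. Hence it is bounded.
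\end{proof}

By Lemma~\ref{bounded}, for some $K$ independent of $k$ the map $u_k$ is equivariantly isotopic to a $K$-quasiconformal homeomorphism. By (d), the latter extends to a $K$-quasiconformal homeomorphism $w_k$ of $\S^2$ with $\rho_k(\gamma)=w_k\gamma w_k^{-1}$. Moving the realizations by isometries, we may assume that all $w_k$ fix three given points.

After passing to a subsequence, $w_k$ converges uniformly to a quasiconformal homeomorphism. So $\rho_k$ converges to a faithful convex cocompact representation $\rho$. We may also assume that $P_k$ converges in the Hausdorff metric to a compact convex set $P$. This set is $\rho(G)$-invariant and contains $\Lambda_\rho$. Hence it is a convex body.

\subsection{The boundary of the limit}

\begin{lm}\label{limit}
There is an equivariant distance-preserving map $j$ from $(\Omega\setminus\tilde V,\tilde d)$ to $\Sigma(P)$.
\end{lm}

\begin{proof}
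We first claim that for $x\in\Omega\setminus\tilde V$ the points $j_k(x)$ stay in a bounded subset of $\H^3$. Otherwise a subsequence converges to some $\xi\in\S^2$. Let $G_x$ be the stabilizer of the component of $\Omega$ containing $x$. For $\gamma\in G_x$ the distances
$$\dist(j_k(x),\rho_k(\gamma)j_k(x))\le\tilde d_k(x,\gamma x)$$
are bounded, so $\rho(\gamma)\xi=\xi$. A subgroup of $\rho(G)$ fixing an ideal point is cyclic. But a cyclic cover of a closed surface of genus greater than one has positive genus, while the components of $\Omega$ are planar. This contradiction proves the claim.

Let $Q$ be a countable dense $G$-invariant subset of $\Omega\setminus\tilde V$. Passing to a diagonal subsequence, we may assume that for every $x\in Q$ the points $j_k(x)$ converge to some $y\in P\cap\H^3$ and the points $u_k(x)$ converge to some $u(x)\in\S^2$. The supporting planes at $j_k(x)$ converge to the plane through $y$ orthogonal to the ray from $y$ to $u(x)$. So this ray is a normal ray of $P$, and $u(x)\notin P$.

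Define $j(x)=\pi(u(x))\in\Sigma(P)$. This map is equivariant on $Q$. By Theorem~\ref{conv} and Lemma~\ref{smooth}, it preserves distances. Since $\Sigma(P)$ is complete, $j$ extends to $\Omega\setminus\tilde V$.
\end{proof}

\begin{lm}\label{cusps}
The map $j$ extends to a continuous injective equivariant map $\Omega\to\partial P\setminus\Lambda_\rho$ that sends $\tilde V$ to ideal points.
\end{lm}

\begin{proof}
By invariance of domain, $j$ is an open embedding of $\Omega\setminus\tilde V$ into the sphere $\partial P$. We equip this sphere with the path metric induced by the Euclidean one.

Take $v\in\tilde V$. Let $\alpha_r$ be the closed horocycle at depth $r$ in the cusp at $v$. It divides its component of $\Omega\setminus\tilde V$ into a punctured disc $E_r$ and the remaining connected part $E'_r$. In the Klein model, Euclidean lengths do not exceed hyperbolic ones. So the Jordan curves $j(\alpha_r)$ have diameters tending to zero as $r\to\infty$, and they bound discs in $\partial P$ with diameters tending to zero.

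Since $j$ is an open embedding, $j(E_r)$ and $j(E'_r)$ lie on different sides of $j(\alpha_r)$. The sets $j(E'_r)$ increase with $r$. Hence for large $r$ it is $j(E_r)$ that lies in the small disc. Therefore $j$ extends continuously to $v$. The point $j(v)$ is ideal, because a sequence tending to $v$ is not a Cauchy sequence for $\tilde d$.

Now $j$ is continuous and injective on the disc $E_r\cup\{v\}$. The image is thus a neighborhood of $j(v)$ in $\partial P$ that contains no other ideal point. As $\Lambda_\rho$ is perfect, $j(v)\notin\Lambda_\rho$. Distinct points of $\tilde V$ have distinct images, since the images of their small punctured neighborhoods are disjoint. Equivariance follows by continuity.
\end{proof}

By Lemma~\ref{ext}, $j$ is a homeomorphism from $\Omega$ onto $\partial P\setminus\Lambda_\rho$. In particular, $j(\Omega\setminus\tilde V)=\Sigma(P)$, and $(\rho,P,j)$ is a convex realization of $d$. This finishes the proof of Theorem~\ref{main}.

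\subsection{The proof of Theorem~\ref{qf}}

Take $M=S_g\times[-1,1]$ with $G$ Fuchsian, so that $\Omega$ is a union of two discs. Put the metrics $d_\pm$ on the two components of $\partial M$. This gives an admissible metric $d$, with $V=V_+\sqcup V_-$.

Suppose that $F$, a polyhedron and maps $j_\pm$ are as in Theorem~\ref{qf}. The closure of the preimage of the polyhedron in $\oH^3$ is an invariant convex body. The extensions of $j_+$ and $j_-$ are homotopic, so they have lifts that are equivariant for one and the same representation. These lifts form a convex realization of $d$. Hence the uniqueness follows from Theorem~\ref{main}.

For existence, let $(\rho,P,j)$ be the convex realization of $d$. Then $\rho$ is quasifuchsian, and $j$ descends to isometries $j_\pm$ with homotopic extensions. The projection $\pi:\S^2\to\partial P$ is surjective and fixes the ideal points of $P$. It maps the two components of $\S^2\setminus\Lambda_\rho$ onto the two components of $\partial P\setminus\Lambda_\rho$. So $V_+$ and $V_-$ give ideal vertices on opposite sides of the Jordan curve $\Lambda_\rho$.

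Let $C\subset P$ be the closed convex hull of $j(\tilde V)$. It remains to show that $C=P$. We have $\Lambda(C)=\Lambda(P)$. This set is not contained in a circle, so $C$ has dimension 3. By Thurston's theorem~\cite{EM}, $\Sigma(C)$ is a complete hyperbolic surface.

Consider the nearest point projection $\pi_C:\partial P\to\partial C$. It is equivariant. It is surjective, because every normal ray of $C$ ends at a point outside $P$ and therefore meets $\partial P$. By Lemma~\ref{contr}, it is 1-Lipschitz from $\Sigma(P)$ to $\Sigma(C)$. Hence $\Sigma(C)/\rho(G)$ has finite area. The set $\partial C\setminus\Lambda_\rho$ consists of two invariant discs, whose quotients are closed surfaces of genus $g$. The surface $\Sigma(C)/\rho(G)$ is obtained from them by removing $|V|$ points. By the Gauss--Bonnet theorem,
$${\rm area}\big(\Sigma(C)/\rho(G)\big)=2\pi(4g-4+|V|)={\rm area}\big(\Sigma(P)/\rho(G)\big).$$

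If some point of $\Sigma(P)$ were outside $C$, then by Lemma~\ref{contr} the map $\pi_C$ would strictly decrease area in a neighborhood of this point. This contradicts the equality of areas. Thus $\partial P\subset C$, and $P=C$. This finishes the proof of Theorem~\ref{qf}.

\end{document}
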